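\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb R}
\newcommand{\Imm}{\operatorname{Imm}}

\title{Global rigidity of generic closed surfaces in 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two generic smooth closed oriented surfaces in $\R^3$ are congruent whenever they are isometric. That is, on a residual set of $C^\infty$ immersions the first fundamental form is a complete invariant, with no restriction on the genus or on the sign of the curvature. For every finite $r\ge3$ we prove that a generic $C^r$ surface is determined by its metric among all $C^r$ surfaces.
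\end{abstract}

\section{Introduction}

The shape of a surface $X:\Sigma\to\R^3$ is described by its metric $g$ and its second fundamental form $\II$. They are related by the Gauss--Codazzi equations
\begin{equation}\label{GC}
\det\II=K\det g,\qquad d^\nabla\II=0,
\end{equation}
where $K$ and $\nabla$ are the curvature and the connection of $g$. By Bonnet's theorem, the pair $(g,\pm\II)$ determines $X$ up to congruence. The global rigidity problem asks which closed surfaces are determined by $g$ alone; see \cite[Chapter 12]{Sp} and \cite{Gh}.

Closed surfaces with $K>0$ have this property, by the theorem of Cohn-Vossen and Herglotz \cite{CV,He}. Alexandrov \cite{Al} proved it for analytic tight surfaces. Nirenberg \cite{Ni} treated smooth tight surfaces, under hypotheses on the parabolic curves and on the closed asymptotic curves. Some hypothesis is necessary, since a smooth closed surface may have uncountably many noncongruent isometric companions \cite{ST}. Ghomi, Qiu, Raffaelli and Zhang \cite{GQRZ} recently showed that this happens even for tight surfaces. Local rigidity is a weaker property: it holds for almost all simply connected closed polyhedra by Gluck's theorem \cite{Gl}, and it is studied for nonconvex spheres of revolution in \cite{Rev}. These results leave open whether global uniqueness is the rule or the exception among nonconvex surfaces.

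We show that it is the rule, in the sense of Baire category. Our main theorem provides a residual set of smooth immersions of any closed oriented surface, in which isometric immersions are congruent. The two immersions need not be close to each other, nor regularly homotopic. The difficulty is that \eqref{GC} changes type along the parabolic curves. We take advantage of the hyperbolic region. Generic dynamics of the asymptotic curves makes the linearized equations overdetermined, and the resulting constraints on the variations of the metric reveal the asymptotic directions.

Section~\ref{sec:settings} introduces the linearized equations and the asymptotic flow, and contains the statements. The main theorem is proved in Section~\ref{sec:proof}, in four steps. Finite regularity calls for a different and shorter argument, which is given in Section~\ref{sec:appendix}.

\section{Geometric settings}\label{sec:settings}

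\subsection{Equations of isometric immersions}

Throughout, $\Sigma$ is a closed connected oriented surface. We write $\Imm^r$ for the space of its $C^r$ immersions into $\R^3$, with the $C^r$ topology. An immersion $X$ has metric $g_X=dX\cdot dX$ and unit normal $n$. The norm of the Sobolev space $H^s$ is $\|\cdot\|_s$. For symmetric $2$-tensors we put, in an oriented orthonormal frame,
\[
A*B=A_{11}B_{22}+A_{22}B_{11}-2A_{12}B_{12},\qquad
(d^\nabla A)_k=\nabla_1A_{2k}-\nabla_2A_{1k}.
\]

Suppose that $X$ moves with velocity $V:\Sigma\to\R^3$. Then the metric varies by $2h$ and the second fundamental form by $\beta$, where
\[
h=D_XV:=\operatorname{sym}(dX\cdot dV),\qquad \beta=n\cdot\nabla^2V .
\]
Linearizing \eqref{GC} and the identity $\nabla^2X=\II\,n$, we obtain
\begin{equation}\label{lin}
\II*\beta=\mathcal Gh,\qquad d^\nabla\beta=\mathcal C_Xh,\qquad
\nabla^2V=\beta n+(\text{terms linear in }dV\text{ and }\nabla h).
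\end{equation}
Here $\mathcal C_X$ is a differential operator of order one. The operator $\mathcal G$ has order two and \emph{depends only on $g_X$}, since it comes from the variation of $K\det g$.

The velocities of rigid motions are called \emph{trivial} fields. We say that $X$ is \emph{infinitesimally rigid} if all $C^4$ solutions of $D_XV=0$ are trivial. A solution is trivial if and only if $\beta=0$ \cite[Chapter 12]{Sp}.

\subsection{The asymptotic flow and escape functions}

Define
\[
p_X(x,\xi)=\II*(\xi\otimes\xi),\qquad \Lambda_X=\{p_X=0\}\subset S^*\Sigma=(T^*\Sigma\setminus0)/\R_+ .
\]
Thus $\Lambda_X$ consists of the conormals of the asymptotic directions. Suppose that $dK\ne0$ on $\{K=0\}$. Then $\II$ vanishes nowhere and $\Lambda_X$ is a regular level set. It has four sheets over the hyperbolic region $\{K<0\}$, which fold over the parabolic curves $\{K=0\}$.

The Hamiltonian flow of $p_X/|\xi|$ induces the \emph{asymptotic flow} on $\Lambda_X$, whose orbits project to asymptotic curves. Its singular points lie over the \emph{cusps}, the parabolic points at which the asymptotic direction is tangent to the parabolic curve. We orient $\Lambda_X$ as the boundary of $\{p_X\ge0\}$. The antipodal map $\xi\mapsto-\xi$ preserves this orientation and reverses the flow.

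Jet transversality gives an open dense set $\mathcal O\subset\Imm^\infty$ on which the following hold (see \cite{BGM,GGS}):
\begin{itemize}
\item $dK\neq0$ on $\{K=0\}$;
\item the singular points of the asymptotic flow are hyperbolic;
\item lines have contact of bounded order with the surface, which therefore contains no straight segment.
\end{itemize}

\begin{definition}
An \emph{escape function} for $X$ is a smooth function $a$ on $T^*\Sigma\setminus0$, positively homogeneous of degree one, such that $H_{p_X}a>0$ on $\{p_X=0\}$. Here $H_p$ is the Hamiltonian vector field of $p$.
\end{definition}

\begin{proposition}\label{prop:giroux}
If $X\in\mathcal O$ has a Morse--Smale asymptotic flow, then it has an escape function.
\end{proposition}

\begin{proof}
The flow directs the characteristic foliation of $\Lambda_X$ in the contact manifold $S^*\Sigma$. By Giroux's theorem \cite{Gi}, a closed oriented surface with a Morse--Smale characteristic foliation is transverse to a contact vector field. This field is generated by a Hamiltonian $a$ of degree one, and transversality means $H_{p_X}a\ne0$. The sign can be adjusted separately near each component of $\Lambda_X$. See also \cite{CdV}.
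\end{proof}

\subsection{The main theorem}

\begin{definition}
A smooth immersion is \emph{tame} if it is infinitesimally rigid and has an escape function.
\end{definition}

Tameness does not depend on the parametrization.

\begin{theorem}\label{thm:main}
There is a residual set $\mathcal R\subset\Imm^\infty$, consisting of tame immersions, with the following property. If $X\in\mathcal R$ and $X'$ is any tame immersion with $g_{X'}=g_X$, then $X'=A\circ X$ for an isometry $A$ of $\R^3$.
\end{theorem}

\begin{corollary}
Let $X,X'\in\mathcal R$. For every isometry $\psi:(\Sigma,g_X)\to(\Sigma,g_{X'})$ there is an isometry $A$ of $\R^3$ with $X'\circ\psi=A\circ X$.
\end{corollary}

In finite regularity nothing has to be assumed about the second surface.

\begin{theorem}\label{thm:finite}
For every integer $r\ge3$ there is a residual set $\mathcal R^r\subset\Imm^r$ with the following property. If $X\in\mathcal R^r$ and $X'$ is any $C^r$ immersion with $g_{X'}=g_X$, then $X'=A\circ X$ for an isometry $A$ of $\R^3$. The same holds if $X'$ is only defined on a connected open subset of $\Sigma$.
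\end{theorem}

\begin{remark}
Embeddings form an open set, so both theorems apply to generic embedded surfaces. The local assertion of Theorem~\ref{thm:finite} fails for $r=\infty$, because small smooth patches with $K\neq0$ can be bent. Theorem~\ref{thm:main} is therefore a global phenomenon. We do not exclude that a generic $C^\infty$ surface has an isometric companion in the meagre set of non-tame immersions.
\end{remark}

\begin{remark}
Comparing the linearized equations at two realizations of the same generic metric is Connelly's idea for bar frameworks \cite{Co}. Estimates by escape functions for Morse--Smale foliations appear in the theory of internal waves \cite{CdV,DZ}. Structurally stable asymptotic curves were studied by Garcia, Gutierrez and Sotomayor \cite{GGS}. Our Step~4 follows Peixoto's scheme \cite{Pe,PdM}. The additional issue there is that only perturbations of the flow coming from perturbations of the immersion are allowed.
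\end{remark}

\section{Proof of the main theorem}\label{sec:proof}

\noindent\textbf{Step 1:} We first show that the companions and the infinitesimal bendings of a generic surface survive all perturbations.

\begin{lemma}\label{lem:fort}
There is a residual set $\mathcal R_0\subset\mathcal O$ such that the following hold for all $X\in\mathcal R_0$ and all smooth $Y:\Sigma\to\R^3$.

\noindent (i) If $X'$ is smooth and $g_{X'}=g_X$, then for every $m$ there are $X'_t\to X'$ in $C^m$, as $t\to0$, with $g_{X'_t}=g_{X+tY}$.

\noindent (ii) If $V\in C^4$ and $D_XV=0$, then there are $V_t\to V$ in $C^3$ with $D_{X+tY}V_t=0$.
\end{lemma}

\begin{proof}
Fort's theorem \cite{Fo} says that a set-valued map with closed graph, from a Baire space to a compact metric space, is lower semicontinuous at the points of a residual set. Closed balls of $C^{m,1}$ are compact in $C^m$. It suffices to apply the theorem to the maps
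\[
X\mapsto\{Z:\ g_Z=g_X,\ \|Z\|_{C^{m,1}}\le L\},\qquad
X\mapsto\{V:\ D_XV=0,\ \|V\|_{C^{3,1}}\le L\}
\]
for all positive integers $m$ and $L$.
\end{proof}

\begin{lemma}\label{lem:infrigid}
Every $X\in\mathcal R_0$ is infinitesimally rigid.
\end{lemma}

\begin{proof}
Let $D_XV=0$ and let $\sigma$ be the cofactor tensor of $\beta$. By \eqref{lin}, $\sigma$ is divergence-free and $\sigma^{ij}\nabla_i\nabla_jX=0$. Hence $\int\langle\sigma,D_XW\rangle=0$ for every field $W$. Pair the equation $D_XV_t+tD_YV_t=0$ with $\sigma$, divide by $t$, and let $t\to0$. We get $\int\langle\sigma,D_YV\rangle=0$ for all $Y$, that is, $\sigma^{ij}\nabla_i\nabla_jV=0$. The normal component of this identity says that $\det\beta=0$.

Suppose that $\beta\ne0$ on some disc, and let the unit field $v$ span its kernel there. The equation $\II*\beta=0$ gives $\II(v,v)=0$. For every vector $w$, the Codazzi equation gives
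\[
-\beta(w,\nabla_vv)=(\nabla_v\beta)(w,v)=(\nabla_w\beta)(v,v)=0,
\]
so $\nabla_vv=0$. The integral curves of $v$ are both asymptotic and geodesic, hence straight. This is impossible in $\mathcal O$. Thus $\beta=0$.
\end{proof}

\medskip
\noindent\textbf{Step 2:} In this step and the next we fix $X\in\mathcal R_0$ and a tame $X'$ with the same metric. We write $\II,p$ and $\II',p'$ for the corresponding objects, and $a$ for an escape function of $X'$. The two immersions have the same curvature, so $\II'$ vanishes nowhere and $\{p'=0\}$ is a regular level set. We show that every variation of the metric produced by $X$ is also produced by $X'$.

Let $E$ be the rank two bundle of symmetric tensors $b$ with $\II'*b=0$, and let $P$ be the restriction of $d^\nabla$ to sections of $E$. Its symbol is $b\mapsto\xi\wedge b$. Suppose that $\II'=\operatorname{diag}(l_1,l_2)$ at a point. The symbol sends the basis $\operatorname{diag}(l_1,-l_2)$, $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ of $E$ to $(-l_1\xi_2,-l_2\xi_1)$ and $(\xi_1,-\xi_2)$, so its determinant is $p'$. Taking the adjugate symbol, we obtain a first order operator $\widetilde P$ such that
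\[
Q=\widetilde PP\quad\text{has principal symbol}\quad p'\cdot\mathrm{Id}.
\]

\begin{lemma}\label{lem:estimate}
There is $s_0\geq0$ with the following property. Let $B,B'$ be scalar pseudodifferential operators of order zero. Assume that $B$ is microsupported in $\{a>0\}$ and that $B'$ is elliptic on $\{a\ge0\}$. Then, for every $s$ and every smooth section $b$ of $E$,
\begin{equation}\label{micro}
\|Bb\|_s\le C_s\big(\|B'Qb\|_{s-1}+\|b\|_{s_0}\big).
\end{equation}
The same holds with $-a$ in place of $a$, and also with $B=B'=\mathrm{Id}$.
\end{lemma}

\begin{proof}
Put $c=e^{-|\xi|/a}a^{s-1/2}$ where $a>0$, and $c=0$ elsewhere. In a conic neighborhood of $\{p'=0\}$ we have $H_{p'}a\ge\gamma|\xi|^2$ with $\gamma>0$. There, for large $s$,
\[
H_{p'}c=c\Big((s-\tfrac12)\frac{H_{p'}a}{a}+\frac{|\xi|H_{p'}a}{a^2}-\frac{H_{p'}|\xi|}{a}\Big)\ge\gamma's\,|\xi|\,c,
\]
with $\gamma'>0$ independent of $s$. Cut $c$ off to this neighborhood and quantize it to an operator $A$.

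The quadratic form $\operatorname{Im}\langle Qb,A^*Ab\rangle$ has principal symbol $\pm cH_{p'}c+O(|\xi|)c^2$, apart from terms supported where $Q$ is elliptic. The $O(|\xi|)$ term comes from $Q-Q^*$ and does not depend on $s$. So the first term dominates for $s\ge s_0$. The sharp G\aa rding inequality and the elliptic estimate \cite[Chapter 18]{Ho} give
\[
\|Ab\|_{1/2}\le C\big(\|B_1Qb\|_{s-1}+\|B_1b\|_{s-1/2}+\|b\|_0\big)
\]
for any $B_1$ of order zero that is elliptic on $\{a\ge0\}$. Together with the elliptic estimate, this controls $b$ in $H^s$ microlocally on $\{a>0\}$.

For small $|\delta|$ the functions $a-\delta|\xi|$ are escape functions with a common $s_0$. Apply the inequality to them for a finite decreasing sequence of $\delta>0$, lowering $s$ by $1/2$ each time. This proves \eqref{micro}. Replacing $Q$ by $-Q$ gives the statement for $-a$. The global estimate follows because $\{a>-\delta|\xi|\}$ and $\{a<\delta|\xi|\}$ cover $T^*\Sigma\setminus0$.
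\end{proof}

Choose a smooth symmetric tensor $e$ with $\II'*e=1$. To a variation $V$ of $X'$, with tensors $h$ and $\beta$, we attach $b=\beta-(\mathcal Gh)e$. By \eqref{lin}, this is a section of $E$ and
\begin{equation}\label{Qb}
Qb=\widetilde P\big(\mathcal C_{X'}h-d^\nabla((\mathcal Gh)e)\big).
\end{equation}
The global estimate and the last identity in \eqref{lin} give $\|V\|_{s+2}\le C(\|h\|_{s+3}+\|V\|_{s+1})$ for large $s$. Since $X'$ is infinitesimally rigid, Rellich's theorem removes the last term. Thus, for all large $s$,
\begin{equation}\label{tame}
\|V\|_s\le C_s\|D_{X'}V\|_{s+1}\qquad\text{if $V$ is $L^2$-orthogonal to the trivial fields of $X'$.}
\end{equation}

\begin{lemma}\label{lem:lift}
For every smooth $Y$ there is a smooth $Y'$, orthogonal to the trivial fields of $X'$, with $D_{X'}Y'=D_XY$.
\end{lemma}

\begin{proof}
Fix a large $s$ and take $X'_t=X'+V_t$ from Lemma~\ref{lem:fort}, with $m\ge s+2$. After composing $X'_t$ with rigid motions that tend to the identity, we may assume that $V_t$ is orthogonal to the trivial fields. Equality of the metrics reads
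\[
2D_{X'}V_t=2tD_XY+t^2\,dY\cdot dY-dV_t\cdot dV_t .
\]
We have $\|dV_t\cdot dV_t\|_{s+1}\le C\|V_t\|_{C^1}\|V_t\|_{s+2}=o(1)\|V_t\|_s$. So \eqref{tame} yields $\|V_t\|_s=O(t)$. A weak limit $Y'\in H^s$ of $V_t/t$ solves the required equation. By infinitesimal rigidity it does not depend on $s$, so it is smooth.
\end{proof}

\medskip
\noindent\textbf{Step 3:} We now deduce that the two second fundamental forms agree up to sign. This proves the theorem, except for the genericity of escape functions, which is left to Step~4.

\begin{lemma}\label{lem:hyp}
At every point with $K<0$ we have $\II'=\pm\II$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:lift} to a normal variation $Y=\varphi n$ of $X$. Then $h=-\varphi\,\II$. Computing $\mathcal Gh$ on the surface $X$, we find $\mathcal Gh=\II*\nabla^2\varphi$ up to a multiple of $\varphi$. By \eqref{Qb} and \eqref{tame}, the section $b$ attached to $Y'$ satisfies
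\begin{equation}\label{F}
Qb=F\varphi,\qquad \|b\|_{s_0}\le C\|\varphi\|_{s_1}
\end{equation}
for some fixed $s_1$. Here $F$ is a differential operator of order four. Its principal symbol is a nonzero constant times $p(\xi)\,\sigma_{\widetilde P}(\xi)(\xi\wedge e)$.

On $\{p'=0\}$ the vector $\sigma_{\widetilde P}(\xi)(\xi\wedge e)$ is nonzero. Indeed, there the symbol of $P$ has rank one, and its range is the kernel of $\sigma_{\widetilde P}$. If $\xi\wedge e=\xi\wedge b_0$ with $b_0\in E$, then $e-b_0=\lambda\,\xi\otimes\xi$. This would give $1=\II'*(e-b_0)=\lambda p'(\xi)=0$.

We claim that $p(z_0)=0$ whenever $z_0=(x_0,\xi_0)$ satisfies $p'(z_0)=a(z_0)=0$ and $K(x_0)<0$. Near $x_0$ choose a first integral $U$ of the corresponding family of asymptotic curves of $X'$, with $dU(x_0)=\xi_0$. Then $p'(x,dU)=0$. Solving the transport equations along these curves gives WKB solutions
\[
w_N\sim e^{iNU}(w_0+N^{-1}w_1+\cdots),\qquad Q^*w_N=O(N^{-\infty}),
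\]
with any prescribed $w_0(x_0)$, supported in a thin strip around the curve through $x_0$.

Along that curve $a(x,dU)$ is strictly monotone and vanishes at $x_0$. Hence, for a small $\delta>0$, we can cut $w_N$ off at both ends of the strip within the region $|a(x,dU)|>2\delta|dU|$. After the cutoff, $Q^*w_N$ is $e^{iNU}$ times an amplitude of size $O(N^2)$ supported in that region, up to $O(N^{-\infty})$. In particular, $\|Q^*w_N\|_{-s}=O(N^{2-s})$.

Take $\varphi_N=\chi e^{iNU}$, where $\chi$ is supported so close to $x_0$ that $|a(x,dU)|<\delta|dU|$ on its support. Let $b_N$ be given by \eqref{F}, extended by complex linearity. Apply Lemma~\ref{lem:estimate} to the escape functions $a\mp\delta|\xi|$, choosing $B'$ so that $B'F\varphi_N=O(N^{-\infty})$. It shows that, for every $s$, the section $b_N$ is $O(N^{s_1})$ in $H^s$ microlocally on $\{|a|>\delta|\xi|\}$. Consequently
\[
\langle F\varphi_N,w_N\rangle=\langle b_N,Q^*w_N\rangle=O(N^{-\infty}).
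\]
The left side equals $N^4\int\chi\langle\sigma_F(x,dU),w_0\rangle+O(N^3)$. Since $\chi$ and $w_0(x_0)$ are arbitrary, $\sigma_F(z_0)=0$. This proves the claim.

Let $\Phi_t$ be the Hamiltonian flow of $p'/|\xi|$. Each $a\circ\Phi_t$ is again an escape function. So the claim applies at all points over $\{K<0\}$ of any orbit on which $a$ has a zero.

Such orbits are dense in $\{p'=0\}$. To see this, note that $da/dt\ge\gamma|\xi|$. If $a>0$ on a whole orbit, then $\int_{-\infty}^0|\xi|\,dt<\infty$, and therefore $|\xi|\to0$ as $t\to-\infty$. The flow preserves the Liouville measure of the cone $\{p'=0\}$, and $\{|\xi|\le\varepsilon\}$ has measure $O(\varepsilon)$. Hence these orbits form a null set. The same is true of the orbits with $a<0$.

Thus $p$ vanishes on both null lines of $p'$ at every hyperbolic point. So $\II=\lambda\II'$ there, and the Gauss equation gives $\lambda^2=1$.
\end{proof}

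\begin{lemma}\label{lem:ell}
The identity $\II'=\pm\II$ also holds on each component $\Omega$ of $\{K>0\}$.
\end{lemma}

\begin{proof}
If $\Omega=\Sigma$, both surfaces are convex by Hadamard's theorem, and we use the theorem of Cohn-Vossen and Herglotz. Otherwise choose a point of $\partial\Omega$ which is not a cusp of $X$. After changing the sign of $\II'$ if necessary, $b=\II'-\II$ vanishes on the hyperbolic side near this point. It therefore vanishes to infinite order along the parabolic curve. The forms $\II$ and $\II'$ are then definite of the same sign on $\Omega$. With $M=\II+\II'$, equations \eqref{GC} give
\[
M*b=0,\qquad d^\nabla b=0 .
\]
This is a first order elliptic system for two unknown functions on $\Omega$. By Carleman's unique continuation theorem, it suffices to show that $b$ vanishes near the chosen point.

The form $M$ does not vanish on the tangent to the parabolic curve, and $\det M$ has a simple zero along that curve. So there are local coordinates with $\Omega=\{y>0\}$ and $M=M_{11}(dx^2+yq\,dy^2)$, where $q>0$ is smooth. The system becomes
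\[
b_{22}=-yq\,b_{11},\qquad \partial_yb_{11}-\partial_xb_{12}=O(|b|),\qquad
\partial_yb_{12}+yq\,\partial_xb_{11}=O(|b|).
\]
Put $\tau=\frac23y^{3/2}$ and $w=\sqrt{yq}\,b_{11}+ib_{12}$. Since $|b|\le C|w|/\sqrt y$, we obtain
\[
|\partial_\tau w+i\sqrt q\,\partial_xw|\le C|w|/\tau .
\]
The function $q$ is H\"older continuous in $(x,\tau)$. Isothermal coordinates, which are $C^1$ up to the boundary, turn this inequality into $|\bar\partial w|\le C|w|/\operatorname{Im}\zeta$ on a half-disc. Define
\[
f(\zeta)=\frac1\pi\int\frac{\bar\partial w}{w}(\eta)\Big(\frac1{\zeta-\eta}-\frac1{\zeta-\bar\eta}\Big)dA(\eta),
\]
with the quotient set to zero where $w=0$. Then $we^{-f}$ is holomorphic, and
\[
|f(\zeta)|\le C\int\frac{dA(\eta)}{|\zeta-\eta|\,|\zeta-\bar\eta|}\le C\big(1+|\log\operatorname{Im}\zeta|\big).
\]
As $w$ vanishes to infinite order on the diameter, $we^{-f}$ tends to zero there. Hence $w=0$.
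\end{proof}

We have shown that $\II'=\pm\II$ at every point of $\Sigma$. Since $\II$ has no zeros and $\Sigma$ is connected, the sign is constant. By Bonnet's theorem, $X$ and $X'$ are congruent.

Let $\mathcal R$ be the set of immersions in $\mathcal R_0$ that have an escape function. They are tame by Lemma~\ref{lem:infrigid}. Having an escape function is an open condition. Thus Theorem~\ref{thm:main} follows from Proposition~\ref{prop:giroux} and Proposition~\ref{prop:MS} below.

\medskip
\noindent\textbf{Step 4:} It remains to establish the following density statement.

\begin{proposition}\label{prop:MS}
The immersions with a Morse--Smale asymptotic flow are dense in $\mathcal O$.
\end{proposition}

We begin by computing the effect of a local perturbation. Near a hyperbolic point, in suitable affine coordinates, the surface is the graph of $f(x,y)=\frac12(y^2-x^2)+O(3)$. The two families of asymptotic curves solve
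\[
y'=m_\pm=\frac{-f_{xy}\pm\rho}{f_{yy}},\qquad \rho=\sqrt{f_{xy}^2-f_{xx}f_{yy}} .
\]
Let $U_\pm$ be their first integrals, normalized by $U_\pm(0,y)=y$, and put $v_\pm=(1,m_\pm)$. Replace $f$ by $f+t\varphi$, where $\varphi$ has small support. Then $\partial_tm_\pm=\mp\nabla^2\varphi(v_\pm,v_\pm)/2\rho$ at $t=0$, where $\nabla^2$ is now the flat Hessian. A curve which enters with $U_\pm=u$ therefore leaves with $U_\pm=u\mp tS_\pm(\varphi)(u)+O(t^2)$, where
\[
S_\pm(\varphi)(u)=\int_{U_\pm=u}\frac{\partial_yU_\pm}{2\rho}\,\nabla^2\varphi(v_\pm,v_\pm)\,dx .
\]

If $S_+$ and $S_-$ are positive, then on $\Sigma$ one family is shifted to its right and the other to its left. This is true for either direction of travel. The sheets of $\Lambda_X$ belonging to different families project to $\Sigma$ with opposite orientations. Hence \emph{on $\Lambda_X$ the orbits in all four sheets are shifted to the same side}.

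Dropping the signs, we have $dU(v)=0$ and $\nabla^2U(v,v)=-U_yy''$. So, for any function $k$ of one variable,
\begin{equation}\label{product}
S(k(U)w)=k\,S(w)+k'\,T(w),\qquad T(w)(u)=-\int_{U=u}\frac{U_y^2\,y''}{2\rho}\,w\,dx .
\end{equation}
In $\mathcal O$ no asymptotic arc is straight. Hence $y''\not\equiv0$, and $T(w)(u_0)\neq0$ for a suitable bump function $w$. This gives two \emph{elementary perturbations}:
\begin{itemize}
\item $\varphi=(U-u_0)w$ shifts the curve $U=u_0$ with nonzero speed;
\item $\varphi=(U-u_0)^2w$ fixes that curve and changes the derivative of its holonomy with nonzero speed.
\end{itemize}
Projections of orbits meet transversally in $\{K<0\}$, except along equal or antipodal arcs. No regular orbit is its own antipode, since the antipodal map would then have a fixed point. So an elementary perturbation can be made to meet a given closed orbit or saddle connection only once. It can also avoid finitely many others, except for the antipode, which is shifted to the same side.

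To handle recurrence we need perturbations that act monotonically on all orbits.

\begin{definition}
Let $W_0\Subset W$ be discs in $\{K<0\}$. A \emph{push} for $(X;W_0,W)$ is a smooth family $X_t$, $|t|\le t_0$, with $X_0=X$ and with the following properties. It is constant outside a rectangle $R\subset W$ bounded by asymptotic curves, whose interior contains $\overline{W_0}$. Moreover, for every orbit crossing the interior of one of the four lifts of $R$, the displacement to the right is strictly increasing in $t$.
\end{definition}

\begin{lemma}\label{lem:push}
Let $W\Subset\{K<0\}$ be a disc and let $x_0\in W$. For every sufficiently small disc $W_0\ni x_0$, there are $C^\infty$-small perturbations of $X$, supported in $W$, which lie in the interior of the set of immersions admitting a push for $(W_0,W)$.
\end{lemma}

\begin{proof}
Use the coordinates above at $x_0$, and let $R=\{|U_\pm|\le\delta\}$ with $\delta$ small. Fix a large $j$ and put $\varepsilon=N^{-j}$. Add to $f$ the ripple $-\varepsilon N^{-2}\cos Nx$, multiplied by a cutoff equal to one on a box containing $R$. The ripple tends to zero in $C^j$ as $N\to\infty$.

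Mark unperturbed quantities by a superscript $0$. In the box, $m=m^0\mp\varepsilon\cos(Nx)/2\rho^0+O(\varepsilon^2)$. Integrating the oscillatory term by parts in the equation $y'=m$ gives the first of the expansions
\begin{equation}\label{ripple}
U=U^0+O\Big(\frac\varepsilon N\Big),\quad
\frac1\rho=\frac1{\rho^0}+\frac{\varepsilon f_{yy}\cos Nx}{2(\rho^0)^3}+O(\varepsilon^2),\quad
y''=(y'')^0\pm\frac{\varepsilon N\sin Nx}{2\rho^0}+O(\varepsilon).
\end{equation}
The other two are direct. These expansions can be differentiated freely in $y$, while each derivative in $x$ costs a factor $N$.

Let $\theta$ be a smooth function of $(U_+,U_-)$, compactly supported along the curves of integration. Unperturbed amplitudes multiplied by oscillating factors integrate to $O(N^{-\infty})$. Hence \eqref{ripple} gives
\begin{equation}\label{resonance}
S_\pm(-N^{-2}\theta\cos Nx)=\varepsilon\int_{U^0_\pm=u}\frac{f_{yy}\,\partial_yU^0_\pm}{8(\rho^0)^3}\,\theta\,dx+O\Big(\frac\varepsilon N\Big),
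\qquad S_\pm(N^{-2}\theta\sin Nx)=O(\varepsilon).
\end{equation}
The main term comes from the mean of $\cos^2Nx$. Its weight is positive for both families.

Let $\chi\ge0$ be a nonzero bump function on $(-\delta/2,\delta/2)$, and put
\[
w^1_\pm=-N^{-2}\chi(U_\mp)\cos Nx,\qquad w^2_\pm=N^{-2}\chi(U_\mp)\sin Nx .
\]
By \eqref{ripple}, $T_\pm(w^1_\pm)=O(\varepsilon/N^2)$, whereas $(N/\varepsilon)T_\pm(w^2_\pm)$ converges to a nowhere vanishing function. Both statements hold with all derivatives in $u\in[-\delta,\delta]$. Therefore $c_\pm=-T_\pm(w^1_\pm)/T_\pm(w^2_\pm)$ is $O(1/N)$ with all its derivatives. Set
\[
w_\pm=w^1_\pm+c_\pm(U_\pm)w^2_\pm,\qquad \varphi=k(U_+)w_++k(U_-)w_- ,
\]
where $k(u)=\exp(-1/(\delta^2-u^2))$ for $|u|<\delta$ and $k=0$ otherwise. Then $\varphi$ is supported in $R$ and $T_\pm(w_\pm)=0$. By \eqref{product},
\[
S_\pm(\varphi)=k\,S_\pm(w_\pm)+S_\pm(k(U_\mp)w_\mp).
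\]
By \eqref{resonance}, $S_\pm(w_\pm)\ge c\,\varepsilon$ with $c>0$. The last term is supported in $|u|\le\delta/2$ and is at least $-C\varepsilon/N$. So, for large $N$,
\begin{equation}\label{positive}
S_\pm(w_\pm)>0\ \text{ on }[-\delta,\delta],\qquad S_\pm(\varphi)>0\ \text{ on }[-\delta/2,\delta/2].
\end{equation}

Fix such an $N$. The same formulas define $w_\pm$ and $\varphi$ for all nearby immersions, and \eqref{positive} persists. It implies $S_\pm(\varphi)\ge c'k$ with $c'>0$.

It remains to control the nonlinear terms near the sides of $R$. Every derivative of $\varphi$ is $O(k(U_\pm)^{3/4})$, for either sign. Also $k^{3/4}(\log k)'$ is bounded. Hence $k(U_\pm)$ stays comparable to its initial value $k(u)$ along an asymptotic curve of $f+t\varphi$. The $t$-derivative of the displacement is therefore
\[
S_\pm(\varphi)(u)+O\big(|t|\,k(u)^{3/2}\big),
\]
which is positive for $|u|<\delta$ and small $t$. After changing the sign of $t$ if necessary, $f+t\varphi$ is a push.
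\end{proof}

We use three classical facts about smooth flows with hyperbolic singular points on a closed connected oriented surface; see \cite[Chapter 4]{PdM} and \cite{ABZ}. A \emph{polycycle} means a cycle of saddle connections which turns to the same side at every saddle.
\begin{itemize}
\item[(F1)] An $\omega$-limit set is a singular point, a closed orbit or a polycycle, or else it contains a nontrivial recurrent orbit. In the last case the original orbit crosses some closed transversal infinitely often.
\item[(F2)] If the flow has a singular point, then every nontrivial recurrent orbit is accumulated by stable and by unstable separatrices.
\item[(F3)] If there are no saddle connections and no nontrivial recurrent orbits, and all closed orbits are hyperbolic, then the flow is Morse--Smale.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:MS}]
Call an unstable separatrix \emph{captured} if it tends to a sink or to a hyperbolic attracting closed orbit. This property survives small perturbations, and the number of saddles is locally constant in $\mathcal O$. Hence every nonempty open subset of $\mathcal O$ contains a connected open set $\mathcal U$ in which no further separatrix can become captured. We find a Morse--Smale flow in $\mathcal U$.

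\emph{(a) In $\mathcal U$, an uncaptured separatrix cannot tend to a closed orbit.} Otherwise use the second elementary perturbation to make that orbit a hyperbolic attractor. The perturbation moves all points of a fixed neighborhood towards the orbit, so the separatrix becomes captured.

\emph{(b) In $\mathcal U$ there are no polycycles.} Suppose there is one, and follow a nearby orbit once around it. If this orbit closes up, shift it by an elementary perturbation supported away from the polycycle. Passing to the antipodal polycycle if necessary, we may assume that the orbit returns closer to the polycycle. The polycycle and a closed transversal then bound an annulus which the flow enters. Shift one of the connections into this annulus. If its antipode belongs to the polycycle, it moves into the annulus as well. The broken separatrix is now trapped in a compact annulus without singular points. By the Poincar\'e--Bendixson theorem it tends to a closed orbit, contrary to (a).

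\emph{(c) Some $X\in\mathcal U$ has no nontrivial recurrence on the components of $\Lambda_X$ that contain singular points.} Choose an immersion in $\mathcal U$ with the maximal number of saddle connections. Let $\Gamma\subset\Sigma$ be the closure of their projections. The immersions in $\mathcal U$ that agree with it to infinite order along $\Gamma$ form a Baire space, and they all have these connections.

Consider the pairs $(W_0,W)$ from a countable base of discs with $W\cap\Gamma=\emptyset$. Each pair determines an open set as in Lemma~\ref{lem:push}. Choose $X$ in our Baire space outside the relative boundaries of all these open sets. By the lemma, $X$ admits a push supported off $\Gamma$ around every hyperbolic point outside $\Gamma$.

Suppose that one of the components in question contains a nontrivial recurrent orbit. Its projection contains a hyperbolic point outside $\Gamma$. Take a push $X_t\in\mathcal U$ there, and a short transversal $I$ at the place where the orbit leaves the lifted rectangle. By (F2), there are points $z_u,z_s\in I$, arbitrarily close to the orbit, on an unstable and on a stable separatrix. Captured separatrices and their antipodes do not accumulate on a nontrivial recurrent orbit. So we may assume that the first separatrix and the antipode of the second are uncaptured. Neither is a connection, because both pass over the rectangle.

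Choose the distance between $z_u$ and $z_s$ smaller than the displacements produced at $t=\pm t_0$. Let $t$ move in the direction that pushes $z_u$ towards $z_s$, and continue the two separatrix arcs joining these points to their saddles. The points $z_u(t)$ and $z_s(t)$ move monotonically towards each other. They meet before $|t|=t_0$, unless the flow time along one of the arcs blows up at some parameter $t_1$.

In the latter case we may assume by symmetry that this is the unstable arc. By (a), (b) and (F1), its separatrix at $t_1$ either is a connection or crosses a closed transversal infinitely often. Take this transversal away from the limit of $z_u(t)$. The number of its crossings with the arc is then constant for $t$ near $t_1$. In the second alternative this bounds the flow time, a contradiction. So in every case a new connection appears while the old ones persist, contrary to maximality.

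\emph{(d) In $\mathcal U$ all unstable separatrices are captured.} For the immersion found in (c), every uncaptured separatrix is a connection, by (a), (b) and (F1). If there is one, follow it and turn right at each saddle. By (b), we eventually reach a captured separatrix. Shifting the last connection slightly to the right captures it too, which is impossible in $\mathcal U$.

\emph{(e) Conclusion.} By (d) and (F2), the flows in $\mathcal U$ have no connections, and nontrivial recurrence can only occur on components without singular points. These are finitely many tori.

If such a torus has no closed orbit, its flow has a global cross-section and an irrational rotation number. As in (c), we may assume that pushes exist around all hyperbolic points. A push closes up a nearly closed orbit, by the intermediate value theorem. The second elementary perturbation makes a closed orbit hyperbolic, hence persistent. Its complement in the torus is an annulus, which carries no nontrivial recurrence. Treating the tori in turn, we obtain an open subset of $\mathcal U$ with no nontrivial recurrence at all.

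Finally, the first elementary perturbation moves the return map of any closed orbit with nonzero speed. The Kupka--Smale argument, that is, Sard's theorem applied to the orbits of bounded period, shows that generically all closed orbits are hyperbolic. Now (F3) applies.
\end{proof}

\section{Appendix: Surfaces of finite regularity}\label{sec:appendix}

We prove Theorem~\ref{thm:finite}. The mechanism is the failure of $L^\infty$ estimates between nonproportional differential operators of the same order, which goes back to de Leeuw and Mirkil \cite{dLM}. We prove the version that we need.

\subsection{An equation with constant coefficients}

Fix $r\ge3$, constants $\eta,L>0$, and a nondegenerate quadratic form $p$ on $\R^2$. Let $\mathcal K$ be a compact set of nondegenerate quadratic forms, none of them proportional to $p$. Call a pair $(\varphi,p')$ \emph{solvable} if there is a function $w$ on $\R^2$ with
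\begin{equation}\label{const}
\|\nabla^rw\|_\infty\le L,\qquad \nabla^{r-2}\big(p'(\partial)w-p(\partial)\varphi\big)=\text{const}.
\end{equation}

\begin{lemma}\label{lem:unsolvable}
There is $\varphi\in C_c^\infty(\R^2)$ with $\|\nabla^r\varphi\|_\infty\le\eta$ such that $(\varphi,p')$ is solvable for no $p'\in\mathcal K$.
\end{lemma}

\begin{proof}
Solvability is preserved under limits in which $p'$ converges and $\nabla^r\varphi$ converges weak-$*$ in $L^\infty$. We first treat a single $p'$.

Suppose that $p'$ is indefinite. Choose $\xi$ with $p'(\xi)=0\ne p(\xi)$, and write $p'(\partial)=\partial_{v_1}\partial_{v_2}$ with $v_1\cdot\xi=0$. Let $\varphi=\varepsilon\cos(\xi\cdot y)$. If $w$ satisfied \eqref{const}, the bounded function $G=\partial_{v_2}\partial_\xi^{r-1}w$ would solve $\partial_{v_1}G=p(\partial)\partial_\xi^{r-1}\varphi$. The right side is nonzero and constant in the direction $v_1$, which is impossible.

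Suppose that $p'$ is definite. Choose a linear complex coordinate $z$ in which $p'(\partial)=\pm\Delta$. Then $p(\partial)=A\partial_z^2+\bar A\partial_{\bar z}^2+B\Delta$ with $A\ne0$. Let $\varphi=\varepsilon\operatorname{Re}(z^{r+1}/\bar z)$. The function $p(\partial)\varphi$ is homogeneous of degree $r-2$, and its $r$-th angular Fourier coefficient is nonzero. Hence $p'(\partial)w_0=p(\partial)\varphi$ has a solution
\[
w_0=\operatorname{Re}(cz^r)\log|z|+(\text{a homogeneous function of degree }r),\qquad c\ne0 .
\]
By Liouville's theorem, a solution of \eqref{const} would differ from $w_0$ by a polynomial. This is impossible, since $\nabla^rw_0$ is unbounded near the origin.

In both cases, cutting off at large scales, and also at small scales in the second case, approximates $\nabla^r\varphi$ weak-$*$ with a bound $C\varepsilon$. So for each $p'$ there is an unsolvable pair with $\varphi\in C_c^\infty$ and $\|\nabla^r\varphi\|_\infty\le\eta$. The same $\varphi$ works for all nearby $p'$. By compactness, finitely many functions $\varphi_i$ suffice for $\mathcal K$. A sum of widely separated translates of them works for all $p'\in\mathcal K$. Otherwise, letting the separation tend to infinity would give one $p'$ for which every $(\varphi_i,p')$ is solvable.
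\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}

Let $B\subset\Sigma$ be a closed coordinate disc and let $j\in\mathbb N$. Define $\mathcal Z(B,j)$ as the set of $X\in\Imm^r$ for which there is $X':B\to\R^3$ with
\[
g_{X'}=g_X,\qquad \|X'\|_{C^{r-1,1}}\le j,\qquad |\II\wedge\II'|\ge1/j\quad\text{on }B .
\]
The wedge product is taken in the three-dimensional space of symmetric tensors. Since $r\ge3$, this set is closed by the Arzel\`a--Ascoli theorem. We show that it has empty interior.

Otherwise its interior contains a smooth $X$ with $K\ne0$ at some interior point of $B$, which we take as the origin. There is $\eta>0$ such that, for each $\varphi\in C_c^\infty(\R^2)$ with $\|\nabla^r\varphi\|_\infty\le\eta$, the immersions
\[
X_N(x)=X(x)+N^{-r}\varphi(Nx)\,n(0)
\]
belong to $\mathcal Z(B,j)$ for large $N$. Their companions $X'_N$ converge in $C^{r-1}$, along a subsequence, to some $X'$ with normal $n'$. Let $T_N$ be the Taylor polynomial of degree $r-1$ of $u_N=X'_N\cdot n'(0)$ at the origin, and put
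\[
w_N(y)=N^r(u_N-T_N)(y/N).
\]
Then $\|\nabla^rw_N\|_\infty\le L$, with $L$ independent of $\varphi$ and $N$. A subsequence converges locally to a function $w$, with weak-$*$ convergence of the derivatives of order $r$.

The Gauss equation gives $\det\II'_N=\det\II_N$. Apply $\partial^\alpha$ with $|\alpha|=r-2$. The left side becomes
\[
\operatorname{cof}(\II'_N)^{ik}\,n'_N\cdot\partial_i\partial_k\partial^\alpha X'_N
\]
plus a continuous function of the $(r-1)$-jet of $X'_N$, and similarly on the right. Put $x=y/N$ and let $N\to\infty$. We obtain \eqref{const} with $p=p_X(0,\cdot)$ and $p'=p_{X'}(0,\cdot)$. The form $p'$ is bounded, has the same determinant as $p$, and stays away from the multiples of $p$. So it belongs to a compact set $\mathcal K$ independent of $\varphi$. This contradicts Lemma~\ref{lem:unsolvable}.

Let $\mathcal R^r$ consist of the immersions that satisfy three conditions: they avoid all the sets $\mathcal Z(B,j)$, with $B$ in a countable base; the form $\II$ vanishes nowhere; and $K\ne0$ on a dense set. The last two conditions are generic by transversality, so $\mathcal R^r$ is residual.

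If $X\in\mathcal R^r$ and $X'$ is a $C^r$ companion on a connected open set, then $\II\wedge\II'=0$ there. By the Gauss equation, $\II'=\pm\II$ wherever $K\neq0$, and by continuity everywhere. The sign is constant because $\II$ has no zeros. Bonnet's theorem completes the proof. \qed

\end{document}
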